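\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ddb}{\tfrac{i}{2\pi}\partial\bar\partial}

\begin{document}

\title{Symplectic embeddings of polydisks in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and notation}

We decide, in every dimension, which polydisks embed symplectically into a ball smaller than their circumscribed ball. In dimension six we find the smallest ball for every polydisk of aspect ratio at most two.

Give $\CC^n$, $n\ge 2$, the form $\omega=\frac i2\sum dz_j\wedge d\bar z_j$. For $a=(a_1,\dots,a_n)$ and $R>0$ put
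\[
P(a)=\{\pi|z_j|^2\le a_j\text{ for all }j\},\qquad B(R)=\{\pi|z|^2\le R\},
\]
and let $c(a)$ be the infimum of those $R$ for which $P(a)$ embeds symplectically into $B(R)$. The function $c$ is symmetric and homogeneous, so unless stated otherwise we assume
\[
1=a_1\le a_2\le\dots\le a_n .
\]
A product of balls of capacities $R$ and $R'$ lies in a ball of capacity $R+R'$. Hence
\begin{equation}\label{subadd}
c(a,a')\le c(a)+c(a'),
\end{equation}
and $c(a)\le a_1+\dots+a_n$. We call the inclusion \emph{optimal} when equality holds in this last bound.

In dimension four, Hind and Lisi \cite{HL} proved that $c(1,2)=3$. Hutchings \cite{Hu} showed that $c(1,s)=1+s$ for $s\le 2$, and that $c(1,s)=2+s/2$ for $2\le s\le 12/5$. Christianson and Nelson \cite{CN} extended the second range to $s\le 2.548$. These proofs use finite energy foliations or embedded contact homology, which are four-dimensional tools. Related results in dimension four appear in \cite{HO,Co,MST}. For $n\ge 3$ the Ekeland--Hofer capacities \cite{EH} give $c(a)\ge n$. This is sharp for the cube, and we know of no other published value of $c$.

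Our main result is the following.

\begin{theorem}\label{main}
For every $n\ge 2$, the inclusion $P(a)\subset B(a_1+\dots+a_n)$ is optimal if and only if
\[
a_1=\dots=a_{n-1}=1\quad\text{and}\quad a_n\le 2 .
\]
\end{theorem}

The restriction $a_n\le 2$ comes from symplectic folding.

\begin{theorem}[{\cite[Proposition 4.3.9]{Sch}}]\label{fold}
If $s>2$ then $c(1,s)\le 2+s/2$.
\end{theorem}

The other restriction has no counterpart in dimension four. It comes from an embedding that improves on the inclusion as soon as two factors are larger than the smallest one, however slightly. This embedding is optimal, and it shows that the middle factor of a six-dimensional polydisk costs nothing.

\begin{theorem}\label{six}
If $1\le a\le b\le 2$, then $c(1,a,b)=2+b$.
\end{theorem}

For example, $P(1,1,2)$ and $P(1,2,2)$ both require a ball of capacity exactly $4$. Theorem \ref{six} is a special case of the next statement.

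\begin{theorem}\label{general}
For every $n\ge2$ and every $a$,
\begin{equation}\label{lower}
c(a)\ \ge\ n-1+\min(a_n,2).
\end{equation}
Equality holds if $a_n\le 2$, at most $(n+1)/2$ of the $a_j$ exceed $1$, and $\sum_{j<n}(a_j-1)\le a_n-1$.
\end{theorem}

When many factors are large, \eqref{lower} is no longer sharp, and the smaller factors contribute again.

\begin{theorem}\label{equal}
Let $a>1$, and let $k\ge1$ be an integer with $k(k+1)/2\le n$. In dimension $2n$,
\[
\min\Bigl\{n+1,\ n+\Bigl\lceil \frac n3\Bigr\rceil(a-1)\Bigr\}\ \le\ c(1,a,\dots,a)\ \le\ n+(n-k)(a-1).
\]
In particular $c(1,a,a,a)=2+2a$ for $a\le 3/2$.
\end{theorem}

These results do not determine the whole function $c$. Our obstruction concerns only balls of capacity less than $n+1$. Below that threshold the answer is complete for $n\le 3$, but only partial for $n\ge 4$. For $n=2$ we get a new proof of the theorem of Hind and Lisi, and no new values.

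\subsection{Organization and outline of the proof}

The embeddings are constructed in Section \ref{construct}. We pull back K\"ahler potentials by polynomial automorphisms of $\CC^n$. The method is that of toric degenerations and Okounkov bodies, as used for embeddings by Witt Nystr\"om \cite{WN} and Kaveh \cite{Ka}. The six-dimensional example is closely related to Biran's decomposition of $\CC P^3$ along a quadric \cite{Bi}.

For the obstructions, suppose that $P(a)$ embeds into $B(R)$ with $R<n+1$. We enlarge the ball and compactify it to $\CC P^n$ so that one product torus in the polydisk becomes monotone. Its Maslov index $2$ disks define a Laurent polynomial $W$. In Section \ref{disks} we show that every exponent of $W$ gives a linear inequality between $a$ and $R$. This adapts the bound of Shelukhin, Tonkonog and Vianna \cite{STV} on straight Lagrangian isotopies.

It remains to show that $W$ has enough exponents. A theorem of Tonkonog \cite{To} determines the constant terms of all powers of $W$. (Mikhalkin and Siegel \cite{MS} use the same Gromov--Witten invariants to count curves asymptotic to ellipsoids.) In Section \ref{periods} we deduce that the polytope cut out by the exponents is bounded, and we bound its volume. The theorems are proved in Section \ref{proofs}. A local monodromy computation is given in Appendix \ref{conifold}.

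\section{Embeddings from polynomial automorphisms}\label{construct}

In this section the $a_j$ need not be ordered or normalized.

Fix a family $F_\epsilon$, $\epsilon>0$, of polynomial automorphisms of $\CC^n$. Write $u$ for the coordinates on the source and $\zeta$ for those on the target. For $J\subset\{1,\dots,n\}$ let $u^J=\prod_{j\in J}u_j$. We say that a set $I\subset\{1,\dots,n\}$ has \emph{degree at most $k$} if, for every $J\subset I$, there are polynomials $g_{J,\epsilon}(\zeta)$ of degree at most $k$ with
\[
g_{J,\epsilon}\circ F_\epsilon\longrightarrow u^J\quad\text{locally uniformly as }\epsilon\to0 .
\]
We always take $g_{\emptyset,\epsilon}=1$.

\begin{lemma}\label{kahler}
Let $I_1,\dots,I_m$ have degrees at most $k_1,\dots,k_m$. Let $\lambda_1,\dots,\lambda_m\ge0$ satisfy
\[
b_j:=\sum_{i\,:\,j\in I_i}\lambda_i\ \ge\ a_j\qquad\text{for all }j.
\]
Then $c(a)\le\sum_i\lambda_ik_i$.
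\end{lemma}

\begin{proof}
Put $R=\sum\lambda_ik_i$ and $\ell(\zeta)=\log(1+|\zeta|^2)$. Recall that $(\CC^n,\ddb(S\ell))$ is symplectomorphic to the interior of $B(S)$. Let $g^i_{J,\epsilon}$ be the polynomials attached to $I_i$. The function
\[
\Phi_\epsilon=\sum_i\lambda_i\log\sum_{J\subset I_i}|g^i_{J,\epsilon}|^2
\]
is smooth and plurisubharmonic, and $\Phi_\epsilon-R\ell$ is bounded above. Since $\sum_{J\subset I}|u^J|^2=\prod_{j\in I}(1+|u_j|^2)$, we have
\[
\Phi_\epsilon\circ F_\epsilon\longrightarrow \Phi_0:=\sum_jb_j\log(1+|u_j|^2)\quad\text{in }C^\infty_{\rm loc}.
\]

The manifold $(\CC^n,\ddb\Phi_0)$ is symplectomorphic to the interior of $P(b)$. So for $\sigma<1$ it contains a compact copy $K$ of $P(\sigma a)$. Choose $\epsilon$ small, and then $\eta>0$ small. The function $\Psi=\Phi_\epsilon+\eta\ell$ is strictly plurisubharmonic, and $\Psi\circ F_\epsilon$ is $C^3$-close to $\Phi_0$ on a fixed compact neighborhood of $K$. Moser's argument gives a symplectic embedding of $K$ into $(\CC^n,\ddb\Psi)$.

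Let $\Psi'$ be the regularized maximum \cite[Lemma I.5.18]{De} of $\Psi$ and $(R+2\eta)\ell-C$. It is smooth and strictly plurisubharmonic. For large $C$ it equals $\Psi$ near the image of $K$. By the growth bound on $\Phi_\epsilon$, it equals $(R+2\eta)\ell-C$ outside a compact set. A second Moser argument, now with compact support, identifies $(\CC^n,\ddb\Psi')$ with the interior of $B(R+2\eta)$. Thus $\sigma c(a)\le R+2\eta$. Let $\eta\to0$ and $\sigma\to1$.
\end{proof}

\begin{proposition}\label{minors}
Let $l\ge1$ and $b_1,\dots,b_l,b\ge1$. Then
\[
c(\underbrace{1,\dots,1}_{l},b_1,\dots,b_l,b)\ \le\ 2l+1+\max\Bigl\{b-1,\ \sum_{j=1}^l(b_j-1)\Bigr\}.
\]
\end{proposition}

\begin{proof}
Name the source coordinates $x_1,\dots,x_l,y_1,\dots,y_l,z$, and define $F_\epsilon$ by
\[
X_j=y_jz+\epsilon^{\,l+1-j}x_j,\qquad Y_j=y_j,\qquad Z=z .
\]
Since $X_j\to y_jz$, each set $\{y_j,z\}$ has degree at most $1$, and so does $\{z\}$. Among the minors of
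$\left(\begin{smallmatrix}1&Y_1&\cdots&Y_l\\ Z&X_1&\cdots&X_l\end{smallmatrix}\right)$ are
\begin{align*}
X_j-Y_jZ&=\epsilon^{\,l+1-j}x_j,\\
Y_{j-1}X_j-Y_jX_{j-1}&=\epsilon^{\,l+1-j}(y_{j-1}x_j-\epsilon\,y_jx_{j-1}).
\end{align*}
So $\{x_1\}$ and the sets $\{y_{j-1},x_j\}$, $2\le j\le l$, have degree at most $2$.

Give weight $1$ to each of these $l$ sets and to $\{y_l,z\}$. This covers every coordinate once, at total degree $2l+1$. Add weight $b_j-1$ on $\{y_j,z\}$ for each $j$. Finally add weight $\max\{0,\,b-1-\sum_j(b_j-1)\}$ on $\{z\}$, and apply Lemma \ref{kahler}.
\end{proof}

\begin{proposition}\label{tower}
If $k\ge 2$ and $n=k(k+1)/2$, then $c(1,a,\dots,a)\le k+(n-k)a$.
\end{proposition}

\begin{proof}
Name the first coordinate $x$. Divide the other $n-1$ coordinates into sets $G_1,\dots,G_{k-1}$ with $|G_j|=j+1$, and let $M_j$ be the product of the coordinates in $G_j$. Let $F_\epsilon$ fix these coordinates and replace $x$ by
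\[
X=M_1+\epsilon M_2+\dots+\epsilon^{k-2}M_{k-1}+\epsilon^{k-1}x .
\]
In the target coordinates, $\epsilon^{1-j}\bigl(X-\sum_{i<j}\epsilon^{i-1}M_i\bigr)$ is a polynomial of degree $j$. Its pullback tends to $M_j$ if $j<k$, and equals $x$ if $j=k$. The proper divisors of $M_j$ have degree at most $j$ already. So $G_j$ has degree at most $j$, and $\{x\}$ has degree at most $k$. Apply Lemma \ref{kahler} with weight $a$ on each $G_j$ and weight $1$ on $\{x\}$, noting that $1+\dots+(k-1)=n-k$.
\end{proof}

\section{Holomorphic disks on a monotone torus}\label{disks}

Let $L$ be a monotone Lagrangian torus in a closed symplectic manifold. Its \emph{potential} is the Laurent polynomial $W_L=\sum_\beta n_\beta\,x^{\partial\beta}$. The sum is over classes $\beta$ of Maslov index $2$, and $n_\beta$ is the signed number of $J$-holomorphic disks in the class $\beta$ whose boundary passes through a given point of $L$. Here $J$ is a generic compatible almost complex structure, and by monotonicity $n_\beta$ does not depend on it. For the Clifford torus in $\CC P^n$ the potential is \cite{ChO}
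\[
W_0=x_1+\dots+x_n+(x_1\cdots x_n)^{-1}.
\]
Write $\ct$ for the constant term of a Laurent polynomial. We use the following result.

\begin{theorem}[{\cite[Theorem 1.1]{To}}]\label{tonkonog}
Let $L$ be a monotone Lagrangian torus in a closed monotone symplectic manifold $X$. For every $N\ge2$, the number $\ct(W_L^N)/N!$ equals the descendant Gromov--Witten invariant $\langle\psi_{N-2}\,{\rm pt}\rangle_{X,N}$. In particular it does not depend on $L$.
\end{theorem}

We return to the normalization $1=a_1\le\dots\le a_n$. Let $e_1,\dots,e_n$ be the standard basis of $\ZZ^n$.

\begin{proposition}\label{potential}
Suppose that $c(a)<R<n+1$. Then there is a Laurent polynomial $W=\sum_pc_px^{-p}$ with the following properties.
\begin{enumerate}
\item $\ct(W^N)=\ct(W_0^N)$ for all $N$.
\item If $c_p\ne0$, then either $p=-e_j$ for some $j$, or all $p_j\ge0$ and there is an integer $d=d(p)\ge1$ with
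\begin{equation}\label{support}
\sum_jp_j=(n+1)d-1,\qquad \sum_jp_ja_j\le dR .
\end{equation}
\end{enumerate}
\end{proposition}

We set $d(-e_j)=0$.

\begin{proof}
Identify $P(a)$ with its image under an embedding into the interior of $B(R_0)$, where $R_0<R$. Use action-angle coordinates $(\rho,\theta)$ on $P(a)$, so that $\rho$ ranges over the box $V=\prod(0,a_j)$ and $\omega=\sum d\rho_j\wedge d\theta_j$. Let $L_\mu$ be the torus $\{\rho=\mu\}$. Choose $t<1$ with $R<(n+1)t$, and put $\mathbf t=(t,\dots,t)$ and $L=L_{\mathbf t}$.

For each $S>R_0$ there is a K\"ahler form $\omega_S$ on $\CC P^n\supset\CC^n$ that equals $\omega$ on $B(R_0)$ and gives a line area $S$. Indeed, take $\ddb f(\log|z|^2)$, where $f''>0$, where $f'(s)=\pi e^s$ as long as $\pi e^s\le R_0$, and where $f'(s)=Se^s/(1+e^s)$ for large $s$. By Moser's theorem $\omega_S$ is isotopic to a multiple of the Fubini--Study form.

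The group $H_2(\CC P^n,L)$ is freely generated by the class $H$ of a line and the classes $A_j$ of the coordinate disks in $P(a)$. Their Maslov indices are $2(n+1)$ and $2$, and their $\omega_{(n+1)t}$-areas are $(n+1)t$ and $t$. So $L$ is monotone for $\omega_{(n+1)t}$. Let $W$ be its potential, in the basis $\partial A_j$. The classes of Maslov index $2$ are
\[
\beta=dH-\sum_jp_jA_j,\qquad \sum_jp_j=(n+1)d-1,
\]
and $\beta$ contributes to the monomial $x^{-p}$. In particular $\ct W=0$. Property (1) now follows from Theorem \ref{tonkonog}.

We claim that
\begin{equation}\label{area}
n_\beta\neq0\quad\Longrightarrow\quad p\cdot\mu<dR\quad\text{for all }\mu\in V.
\end{equation}
It suffices to treat $\mu\ne\mathbf t$. Let $\chi$ be a compactly supported function on $V$ that equals $1$ near the segment from $\mathbf t$ to $\mu$. Let $h$ be the time one map of the vector field $\chi\cdot(\mu-\mathbf t)$. Then $\psi(\rho,\theta)=(h(\rho),\theta)$ extends by the identity to a diffeomorphism of $\CC P^n$ taking $L$ to $L_\mu$. The form $\psi^*\omega_R$ vanishes on $L$, and its integral over $\beta$ is $dR-p\cdot\mu$. We will find an $\omega_{(n+1)t}$-compatible $J$ that is tamed by $\psi^*\omega_R$.

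Choose linear coordinates $s$ on $V$ with $\partial_{s_1}=\mu-\mathbf t$. Let $\vartheta$ be the dual angle coordinates, so that $\omega=\sum ds_j\wedge d\vartheta_j$. Then $h=(h_1,s_2,\dots,s_n)$ with $\partial_1h_1>0$. For $\kappa>0$, define $J$ near the support of $\psi$ by $JE_j=E_j'$, where
\[
E_1=\partial_{s_1},\quad E_1'=\partial_{\vartheta_1},\qquad E_j=\kappa\,\partial_{s_j},\quad E_j'=\kappa^{-1}\partial_{\vartheta_j}\quad(j\ge2).
\]
This $J$ is compatible with $\omega$. For $\xi=\sum(\sigma_jE_j+\tau_jE_j')$ we compute
\[
\psi^*\omega(\xi,J\xi)=\partial_1h_1\,(\sigma_1^2+\tau_1^2)+\sum_{j\ge2}\Bigl(\sigma_j^2+\tau_j^2+\kappa\,\partial_jh_1\,(\sigma_1\sigma_j+\tau_1\tau_j)\Bigr),
\]
which is positive definite when $\kappa$ is small. Extend $J$ to be $\omega$-compatible on $B(R_0)$, and standard near $\partial B(R_0)$ and outside it. Then $J$ is compatible with $\omega_{(n+1)t}$ and tamed by $\psi^*\omega_R$. Tameness is an open condition, so we may perturb $J$ to be generic. If $n_\beta\ne0$ there is a $J$-holomorphic disk in the class $\beta$, and its $\psi^*\omega_R$-area is positive. This proves \eqref{area}.

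Taking the supremum over $\mu$ in \eqref{area} gives $\sum_j\max(p_j,0)\,a_j\le dR$. So $d\ge0$. If $d=0$, then all $p_j\le0$ and $\sum p_j=-1$, so $p=-e_j$ for some $j$. Suppose that $d\ge1$ and some $p_j$ is negative. Then $\sum_j\max(p_j,0)\ge(n+1)d$, which contradicts $R<n+1$. This proves (2).
\end{proof}

\section{Periods and volume}\label{periods}

It is a familiar principle in mirror symmetry that the leading asymptotics of a period compute the volume of a polytope; see for example \cite{AGIS}. We know nothing about the signs or the genericity of the coefficients of $W$, so we give an argument that needs no such information.

\begin{proposition}\label{volume}
Let $W$ be a complex Laurent polynomial in $n\ge2$ variables with $\ct(W^N)=\ct(W_0^N)$ for all $N$. Then
\[
Q=\{u\in\RR^n:\ v\cdot u\le1\text{ for every exponent }v\text{ of }W\}
\]
is bounded, and $\vol(Q)\le(n+1)^n/n!$.
\end{proposition}

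\begin{proof}
Let $\TT=(\CC^*)^n$ and $\Omega=\bigwedge_jdx_j/x_j$. Let $\delta=\{|x_1|=\dots=|x_n|=1\}$ and $Z_T=\{W=T\}\subset\TT$. For $T>n+1$ put
\[
\nu(T)=\vol\{u\in\RR^n:\ W_0(e^{u_1},\dots,e^{u_n})\le T\}.
\]
The simplex $\{u_j\le1,\ \sum u_j\ge-1\}$ has volume $(n+1)^n/n!$, so
\begin{equation}\label{nu}
\nu(T)\sim\frac{(n+1)^n}{n!}\log^nT\qquad(T\to\infty).
\end{equation}

\medskip\noindent\textbf{Step 1: a cycle with known period.}
For large $|T|$,
\[
G(T):=\int_\delta\frac{\Omega}{T-W}=(2\pi i)^n\sum_{N\ge0}\ct(W^N)\,T^{-N-1}.
\]
By hypothesis this function is the same for $W$ and $W_0$. It is therefore holomorphic on $|T|>n+1$. By Lemma \ref{variation}, continuing it once around $T=n+1$ changes it by $\pm2\pi i\,\nu'(T)$.

There is a finite set $\Sigma\subset\CC$ outside which the $Z_T$ are smooth, and both the $Z_T$ and their complements $\TT\setminus Z_T$ form locally trivial families \cite[Corollaire 5.1]{Ve}. Take a real number $T_0$ larger than $\max_\delta|W|$ and than the moduli of the points of $\Sigma$. Choose a loop in $\CC\setminus\Sigma$ that runs from $T_0$ close to the real axis, circles $n+1$ once, and returns the same way. Transporting $\delta$ along this loop gives a class $\delta'\in H_n(\TT\setminus Z_{T_0};\ZZ)$. Integration over $\delta'$ gives the continuation of $G$.

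The class $\delta'-\delta$ vanishes in $H_n(\TT)$. By the exact sequence
\[
H_{n-1}(Z_{T_0})\longrightarrow H_n(\TT\setminus Z_{T_0})\longrightarrow H_n(\TT),
\]
it is the tube over an integral class $\gamma\in H_{n-1}(Z_{T_0})$. Let $\gamma_T$ be the transport of $\gamma$ along the ray $[T_0,\infty)$. Leray's residue formula (see \cite{Ph}) gives
\begin{equation}\label{residue}
\int_{\gamma_T}\frac{\Omega}{dW}=\pm\nu'(T)
\end{equation}
for $T$ near $T_0$. Both sides are analytic, so \eqref{residue} holds along the whole ray.

\medskip\noindent\textbf{Step 2: a semialgebraic chain.}
After increasing $T_0$, Hardt's theorem \cite[Theorem 9.3.2]{BCR} gives a semialgebraic trivialization of $W$ over $[T_0,\infty)$. Represent $\gamma_{T_0}$ by a compact semialgebraic cycle. Its transport over $[T_0,T]$ is a semialgebraic $n$-chain $\Xi_T$ with boundary $\gamma_T-\gamma_{T_0}$. The form $\Omega$ is closed and vanishes on each $Z_T$, so $\int_{\Xi_T}\Omega$ depends only on the relative homology class of $\Xi_T$. Up to sign, its derivative in $T$ is the left side of \eqref{residue}. By \eqref{nu},
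\begin{equation}\label{asymp}
\int_{\Xi_T}\Omega\ \sim\ \pm\frac{(n+1)^n}{n!}\log^nT .
\end{equation}

We now evaluate this integral in a second way. Write $x_j=e^{u_j+i\theta_j}$, so that $\Omega=\bigwedge_j(du_j+i\,d\theta_j)$. We use two consequences of semialgebraicity.

First, semialgebraic functions of $T$ grow at most polynomially. So there is a constant $C$ with $|u_j|\le C\log T$ on $\Xi_T$ for all large $T$.

Second, consider any map to $\RR_{>0}^{n-k}\times(S^1)^k$ whose $j$th component is either $|x_j|$ or $x_j/|x_j|$. It is semialgebraic, and all the $\Xi_T$ lie in one semialgebraic set of dimension at most $n$. So almost all of its fibers in that set are finite, with a uniform bound on their cardinality.

By the area formula, a term of $\Omega$ containing $k$ factors $d\theta_j$ therefore contributes $O(\log^{n-k}T)$. Hence
\begin{equation}\label{degree}
\frac1{\log^nT}\int_{\Xi_T}\Omega=\int_{\RR^n}m_T(u)\,du+O\Bigl(\frac1{\log T}\Bigr),
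\end{equation}
where $m_T(u)\in\ZZ$ is the degree at $u$ of the map
\[
\Lambda_T:\Xi_T\to\RR^n,\qquad \Lambda_T(x)=\frac{(\log|x_1|,\dots,\log|x_n|)}{\log T}.
\]
The functions $m_T$ are uniformly bounded almost everywhere and vanish outside $[-C,C]^n$. Each is locally constant off $\Lambda_T(\gamma_T)\cup\Lambda_T(\gamma_{T_0})$.

\medskip\noindent\textbf{Step 3: the degree.}
For an exponent $v$ of $W$ put
\[
U_v=\{u:\ v\cdot u>1,\ \text{and }v\cdot u>v'\cdot u\text{ for all other exponents }v'\}.
\]
These sets and the interior of $Q$ cover $\RR^n$ outside finitely many hyperplanes. Let $K$ be a compact subset of one of them with $0\notin K$. On $\Lambda_T^{-1}(K)$, one term of $T-W$ exceeds all the others by a positive power of $T$. So for large $T$ the set $K$ misses $\Lambda_T(\gamma_T)$. It also misses $\Lambda_T(\gamma_{T_0})$, which shrinks to the origin. If $K$ is connected, it follows that $m_T$ is constant on $K$ for large $T$.

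If $u\in U_v$, then the ray $\{su:s\ge1\}$ stays in $U_v$ and leaves $[-C,C]^n$. Thus $m_T(u)=0$ for large $T$. The interior of $Q$ with the origin removed is connected, since $n\ge2$. So along a sequence $T\to\infty$ the functions $m_T$ converge there to an integer $m$, and $m=0$ if $Q$ is unbounded. By dominated convergence, the right side of \eqref{degree} tends to $0$ if $Q$ is unbounded, and to $m\vol(Q)$ otherwise. Comparing with \eqref{asymp}, we see that $Q$ is bounded and that
\[
|m|\vol(Q)=\frac{(n+1)^n}{n!}.
\]
Since $m$ is a nonzero integer, the proposition follows.
\end{proof}

Now let $W=\sum c_px^{-p}$ be as in Proposition \ref{potential}, and define
\[
\Delta=\{\mu\in\RR^n:\ p\cdot\mu\le d(p)\text{ whenever }c_p\ne0\}.
\]
We have $\sum p_j=(n+1)d(p)-1$ for every such $p$. So the substitution $u=(1,\dots,1)-(n+1)\mu$ turns the inequality $-p\cdot u\le1$ into $p\cdot\mu\le d(p)$, and identifies $Q$ with $\Delta$. By Proposition \ref{volume},
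\begin{equation}\label{delta}
\Delta\text{ is bounded}\qquad\text{and}\qquad\vol(\Delta)\le\frac1{n!}.
\end{equation}

\section{Proofs of the theorems}\label{proofs}

\begin{proof}[Proof of Theorem \ref{general}]
If $c(a)\ge n+1$ then \eqref{lower} holds. Otherwise take any $R$ with $c(a)<R<n+1$, and let $W$ and $\Delta$ be as above. If $p_n\le0$ whenever $c_p\ne0$, then $\Delta$ contains the ray through $e_n$, contrary to \eqref{delta}. So some exponent has $p_n\ge1$. It has $d\ge1$ and all $p_j\ge0$, and \eqref{support} gives
\[
dR\ \ge\ \sum_jp_j+(a_n-1)\ =\ (n+1)d+a_n-2 .
\]
Since $R<n+1$, we obtain
\[
a_n-2\ \le\ d(R-n-1)\ \le\ R-n-1 .
\]
Letting $R$ decrease to $c(a)$ proves \eqref{lower}.

Now assume the hypotheses for equality, and let $r$ be the number of $a_j$ that exceed $1$. If $r\le1$, the inclusion gives $c(a)\le n-1+a_n$. If $r\ge2$, apply Proposition \ref{minors} with $l=r-1$ and $b=a_n$ to the $r$ large factors and $r-1$ of the unit factors. These $2r-1$ factors require capacity at most $2r-2+a_n$. The other $n-2r+1$ factors equal $1$, so \eqref{subadd} gives $c(a)\le n-1+a_n$.
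\end{proof}

\begin{proof}[Proof of Theorem \ref{six}]
For $n=3$ and $a_3\le2$, the remaining hypotheses for equality in Theorem \ref{general} hold automatically.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $a_{n-1}=1$ and $a_n\le2$, then \eqref{lower} reads $c(a)\ge\sum a_j$.

If $a_n>2$, apply Theorem \ref{fold} to the first and last factors. By \eqref{subadd},
\[
c(a)\le\sum_ja_j-\Bigl(\frac{a_n}2-1\Bigr)<\sum_ja_j .
\]
If $a_{n-1}>1$, then $n\ge3$, and Proposition \ref{minors} with $l=1$ gives $c(1,a_{n-1},a_n)\le2+a_n$. By \eqref{subadd} again,
\[
c(a)\le\sum_ja_j-(a_{n-1}-1)<\sum_ja_j .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{equal}]
The upper bound is the inclusion if $k=1$. Otherwise it follows from Proposition \ref{tower} and \eqref{subadd}. For $n\le3$ the lower bound is \eqref{lower}. So let $n\ge4$, and put $q=\lceil n/3\rceil-1$, so that $1\le q\le(n-1)/3$. Suppose, for a contradiction, that
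\[
c(1,a,\dots,a)<R<\min\{n+1,\ n+(q+1)(a-1)\}.
\]

Let $p$ be an exponent with $d=d(p)\ge1$, and put $p'=p_2+\dots+p_n$. By \eqref{support},
\[
p'(a-1)\ \le\ 1+d(R-n-1)\ \le\ R-n\ <\ (q+1)(a-1).
\]
Hence $p'\le q$. Consider the set of $\mu$ with
\[
0\le\mu_1\le\frac1{n+1},\qquad 0\le\mu_j\le y:=\frac{1-(n-q)\mu_1}{q}\quad(j\ge2).
\]
On this set $q(y-\mu_1)=1-n\mu_1\ge0$. Therefore
\begin{align*}
p\cdot\mu&\le\bigl((n+1)d-1\bigr)\mu_1+p'(y-\mu_1)\\
&\le(n+1)(d-1)\mu_1+1\ \le\ d .
\end{align*}
The inequalities for $p=-e_j$ hold as well, so the set lies in $\Delta$. Integrating over $\mu_1$ gives
\begin{equation}\label{est}
\vol(\Delta)\ \ge\ \frac{1-\bigl(\frac{q+1}{n+1}\bigr)^n}{n(n-q)\,q^{n-1}} .
\end{equation}

Put $N=n-1$. The numerator in \eqref{est} is at least $1-(2/5)^4>0.97$, and the denominator is at most $nN(N/3)^N$. We have $N!\ge\sqrt{2\pi N}\,(N/e)^N$ and $(3/e)^N\ge1+N/10\ge2\sqrt{N/10}$. So
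\[
n!\,\vol(\Delta)\ \ge\ 0.97\,\frac{\sqrt{2\pi N}}{N}\Bigl(\frac3e\Bigr)^N\ \ge\ 0.97\cdot2\sqrt{\frac{2\pi}{10}}\ >\ 1,
\]
which contradicts \eqref{delta}.

Finally, for $n=4$, $k=2$ and $a\le3/2$, both bounds equal $2+2a$.
\end{proof}

\begin{remark}
The obstruction and the six-dimensional construction fit together as follows. By Vandermonde's identity, the powers of
\[
x_1+x_2+x_3+\frac1{x_1^2x_2}+\frac1{x_1^2x_3}
\]
have the same constant terms as those of $W_0$. For this polynomial \eqref{support} reads $R\ge2+\max(a_2,a_3)$, and
\[
\Delta=\{\mu\ge0:\ 2\mu_1+\max(\mu_2,\mu_3)\le1\}
\]
has volume exactly $1/6$. The analogous polytope in dimension eight would be too large. This is why $c(1,a,a)=2+a$ for $a$ near $1$, whereas $c(1,a,a,a)>3+a$.
\end{remark}

\appendix

\section{The variation at $T=n+1$}\label{conifold}

The following is a case of the Picard--Lefschetz formula. We include a proof because the constant matters. The notation is that of Section \ref{periods}.

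\begin{lemma}\label{variation}
The function $G(T)=\int_\delta\Omega/(T-W_0)$ continues analytically along all paths in a small punctured disk around $n+1$. Let $G^*$ be the result of one turn. Then $G^*-G$ extends holomorphically to a neighborhood of the ray $(n+1,\infty)$, and on this ray it equals $\pm2\pi i\,\nu'(T)$.
\end{lemma}

\begin{proof}
The function $u\mapsto W_0(e^u)$ on $\RR^n$ is analytic, proper and strictly convex, with a nondegenerate minimum $n+1$ at $u=0$. So $\nu$ is analytic on $(n+1,\infty)$, and it suffices to consider small $\tau=T-n-1$.

By the Morse lemma there are holomorphic coordinates $w$ near $u=0$, real for real $u$, with $W_0=n+1+\sum w_j^2$. Write $\Omega=\phi(w)\,dw_1\wedge\dots\wedge dw_n$. Define a holomorphic germ $M$ by
\[
M(r^2)=\int_{S^{n-1}}\phi(r\sigma)\,d\sigma .
\]
Integrating over the real ball $|w|^2\le\tau$ gives
\begin{equation}\label{nuprime}
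\nu'(T)=\pm\tfrac12M(\tau)\,\tau^{n/2-1}.
\end{equation}

On $\delta$ we have $\operatorname{Re}W_0<n+1$ except at $u=0$. Near that point $\delta$ is a graph $w=is+r(s)$ over $s\in\RR^n$, with $r$ real and $r(s)=O(|s|^2)$. Cutting off $r$ near $s=0$ deforms $\delta$ and preserves this inequality. So we may assume that $\delta$ contains a ball $\{is:|s|\le\varrho\}$. The rest of $\delta$ contributes a function that is holomorphic at $\tau=0$. Up to such a function,
\[
G=\pm i^n\int_{|s|\le\varrho}\frac{\phi(is)}{\tau+|s|^2}\,ds=\pm\frac{i^n}2\int_0^{\varrho^2}\frac{M(-y)\,y^{n/2-1}}{\tau+y}\,dy .
\]

This Cauchy integral is holomorphic off $[-\varrho^2,0]$. It continues across the interior of that segment with jump $\pm\pi i\cdot i^nM(\tau)(-\tau)^{n/2-1}$. Completing the turn to positive $\tau$ replaces $(-\tau)^{n/2-1}$ by $(\pm i)^{n-2}\tau^{n/2-1}$. Thus
\[
G^*-G=\pm\pi i\,M(\tau)\,\tau^{n/2-1},
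\]
and the lemma follows from \eqref{nuprime}.
\end{proof}

\end{document}
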